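\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gt}{g_4^{\mathrm{top}}}
\newcommand{\ga}{g_{\mathrm{alg}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Solvable knots of large topological four-genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all~$n$ and~$g$, we find an $(n)$-solvable knot of topological four-genus~$g$.
This answers a question of Cha, previously settled for~$n\le2$. We also determine which
topological four-genera occur among the knots with a given Seifert matrix. The largest
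one is the algebraic genus, which answers a question of Feller and Lewark for knots.
\end{abstract}

\maketitle

\section{Introduction}

Most computations of the topological four-genus~$\gt$ rely on the Seifert form alone.
It gives lower bounds, such as the signatures and Taylor's invariant~\cite{Tay}.
Through Freedman's disc theorem~\cite{Free} it also gives upper bounds, by a criterion of
Baader, Feller, Lewark and Liechti~\cite{BFLL}. Bounds of the two kinds meet for
Liechti's divide knots, which have topological four-genus one and arbitrary smooth
four-genus~\cite{Lie}. In general they do not, and one would like to know how much of the
topological four-genus the Seifert form and its higher-order analogues can see.

The higher-order invariants are organised by the filtration of the concordance group by
$(n)$-solvable knots, due to Cochran, Orr and Teichner~\cite{COT1}. A $(0.5)$-solvable
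knot is algebraically slice, a $(1.5)$-solvable knot has vanishing Casson--Gordon
obstructions, and so on along the derived series. Every level contains knots that are not
slice, by work of Cochran and Teichner~\cite{CT} and of Cochran, Harvey and
Leidy~\cite{CHL1}. Less is known about their genus. Gilmer found algebraically slice knots
of large four-genus~\cite{Gil}. Cha found $(1)$-solvable ones, and asked whether
$(n)$-solvable knots can have arbitrarily large topological four-genus for
every~$n$~\cite{Cha1}. To our knowledge, the best result so far is the case~$n=2$, due to
Cha, Miller and Powell~\cite{CMP}. Their knots are also $2$-bipolar in the sense of
Cochran, Harvey and Horn~\cite{CHH}. We answer the question for all~$n$.

\begin{thm}
\label{main_thm}
For all positive integers~$n$ and~$g$, there is a knot of topological four-genus~$g$
that is $(n)$-solvable and $n$-bipolar.
\end{thm}

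The genus can even grow linearly along the multiples~$mK=K\#\cdots\#K$ of a single knot,
and it cannot be cancelled by knots from the next level of the filtration.

\begin{thm}
\label{stable_thm}
For all~$n\ge1$ and~$\varepsilon>0$, there is an $(n)$-solvable knot~$K$ with~$\gt(K)=1$
such that
\[\gt(mK\#L)\ge(1-\varepsilon)m\]
for every~$m\ge1$ and every $(n.5)$-solvable knot~$L$.
\end{thm}

The knots are iterated satellites, and the obstruction is a von Neumann signature, as
in~\cite{CHL1}. The difficulty is to show that the meridians of the innermost companions
survive in a solvable quotient of the fundamental group of the surface complement. For a
slice disc, duality shows that half of each higher-order Alexander module survives. For a
surface of genus~$g$, this holds up to an error term with~$2g$ generators. But over the
noncommutative rings in question, the direct sum of many torsion modules may be cyclic,
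and then the error term can swallow everything.

We get around this by changing the coefficients at each level. We construct a finite cover
and a nilpotent quotient of its fundamental group in which many lifted meridians are equal
to one \emph{central} element~$z$. Localising at~$z-1+z^{-1}$ gives a noncommutative
discrete valuation ring, over which the number of generators is additive. Since this
polynomial is cyclotomic, the curves that survive can again be made central in a nilpotent
quotient, after passing to a further finite cover. So the argument can be repeated.

Theorem~\ref{stable_thm} has the following consequence for Livingston's stable
four-genus~$\lim_{m\to\infty}\gt(mK)/m$, which a priori is only a seminorm~\cite{Liv2}.

\begin{cor}
For every~$n\ge1$, the group of concordance classes of $(n)$-solvable knots contains a free
abelian subgroup of infinite rank on which the stable topological four-genus is a norm.
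\end{cor}

Indeed, take one knot from Theorem~\ref{stable_thm} for each level~$j\ge n$,
with~$\varepsilon=\frac12$. If the first nonzero coefficient of a linear combination of
these knots is~$m$, then its stable four-genus is at least~$|m|/2$.

Our last result says exactly what the Seifert form knows about~$\gt$. Let~$V$ be a Seifert
matrix of a knot, of size~$2h$. Taylor's invariant~$t(V)$ is~$h$ minus the maximal rank of
a subgroup of~$\ZZ^{2h}$ on which~$V$ vanishes. A subgroup is \emph{Alexander-trivial} if
the restriction~$A$ of~$V$ to it has~$\det(tA-A^\top)$ a unit in~$\ZZ[t^{\pm1}]$.
By~\cite[Proposition~3]{BFLL}, such a subgroup of rank~$2k$ gives the bound~$\gt\le h-k$.
The \emph{algebraic genus}~$\ga(V)$ is the best bound obtained in this way from the
matrices S-equivalent to~$V$. Feller and Lewark introduced it and asked whether it is the
best upper bound for~$\gt$ that the Seifert form can give~\cite{FL1}.

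\begin{thm}
\label{seifert_thm}
The topological four-genera of the knots with Seifert matrix~$V$ are exactly the
integers~$g$ with~$t(V)\le g\le\ga(V)$.
\end{thm}

The lower end is due to Taylor~\cite{Tay}. At the upper end, it was known from work of
Livingston~\cite{Liv1} and Kim~\cite{Kim} that every~$V$ with nontrivial Alexander
polynomial belongs to a knot that is not slice, and Feller and Lewark obtained partial
results in higher genus from Casson--Gordon invariants~\cite{FL1}.

\begin{remark}\emph{
Every topological concordance class contains a strongly quasipositive knot, by a theorem of
Borodzik and Feller~\cite{BF}. So the knot in Theorem~\ref{stable_thm} can be chosen
strongly quasipositive. We do not know whether it can be chosen fibred.
}\end{remark}

\noindent
\textbf{Organisation}. Section~\ref{basics} collects the facts about four-manifolds and
signatures that we need. Section~\ref{proof} contains the proof of
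Theorems~\ref{main_thm} and~\ref{stable_thm}, and Section~\ref{proof2} that of
Theorem~\ref{seifert_thm}.

\section{Slice surfaces and von Neumann signatures}
\label{basics}

Manifolds are compact, oriented and topological, and surfaces are locally flat. We
write~$M_K$ for the zero-surgery on a knot~$K$, and~$\lambda$ for equivariant intersection
forms. The derived series of a group~$G$ is denoted by~$G^{(k)}$. The rational derived
series is defined by~$G_r^{(0)}=G$
and~$G_r^{(k+1)}=\ker\bigl(G_r^{(k)}\to\HH_1(G_r^{(k)};\QQ)\bigr)$.

\subsection{Solvable knots}
We refer to~\cite{COT1} for the definition of solvable knots, and to~\cite{CHH} for
$n$-positive and $n$-negative knots. A knot is $n$-bipolar if it is both. We use the
following properties, see~\cite{COT1,COT2,CHL2,CHH}.

\begin{enumerate}
\item[(S1)] Knots with Arf invariant zero are $(0)$-solvable. The right-handed trefoil is
$0$-positive and the left-handed trefoil is $0$-negative. At every level, the three classes
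are closed under connected sum.
\item[(S2)] Let~$P$ be a pattern of winding number zero that sends the unknot to a ribbon
knot. If~$J$ is $(n)$-solvable, $n$-positive or $n$-negative, then~$P(J)$ has the same
property with~$n+1$ in place of~$n$.
\item[(S3)] If~$L$ is $(n.5)$-solvable, then~$M_L$ bounds a connected four-manifold~$W_L$
of signature zero with~$\HH_1(M_L)\cong\HH_1(W_L)$ and~$b_2(W_L)=2c$, which has the
following property. For~$\pi=\pi_1(W_L)$, there are classes
\[\ell_1,\dots,\ell_c\in\HH_2\bigl(W_L;\ZZ[\pi/\pi^{(n+1)}]\bigr),\qquad
\ell^*_1,\dots,\ell^*_c\in\HH_2\bigl(W_L;\ZZ[\pi/\pi^{(n)}]\bigr)\]
with~$\lambda(\ell_i,\ell_j)=0$ over~$\ZZ[\pi/\pi^{(n+1)}]$
and~$\lambda(\ell_i,\ell_j^*)=\delta_{ij}$ over~$\ZZ[\pi/\pi^{(n)}]$.
\end{enumerate}

\begin{lem}
\label{manifold}
Let~$L$ be $(n.5)$-solvable and let~$\gt(K\#L)=g$. Then~$M_K$ bounds a connected
four-manifold~$W$ of signature zero such that~$\HH_1(M_K)\to\HH_1(W)$ is an
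isomorphism,~$b_3(W)=0$,~$b_2(W)=2g+2c$, and~$W$ carries
classes~$\ell_1,\dots,\ell_c,\ell_1^*,\dots,\ell_c^*$ as in~\textup{(S3)}. If~$L$ is the
unknot, we may take~$c=0$.
\end{lem}

\begin{proof}
Take the exterior of a genus~$g$ surface~$\Sigma$ for~$K\#L$, and glue the product of a
handlebody and a circle to it along~$\Sigma\times\mathbf{S}^1$. For a suitable framing, the
result has boundary~$M_{K\#L}$, first homology~$\ZZ$ generated by a meridian, second Betti
number~$2g$ and signature zero, see~\cite{Cha1,Pow}. This settles the case of the unknot.

In general, we attach the standard cobordism between~$M_{K\#L}$ and~$M_K\sqcup M_L$, which
has Euler characteristic and signature zero and identifies the three
meridians~\cite{COT2}. Then we cap off~$M_L$ by~$-W_L$. The resulting manifold has the
required signature and first homology. Hence~$\HH_3(W)\cong\HH^1(W,M_K)=0$,
and~$b_2(W)=\chi(W)=2g+2c$. The classes are the images of those in~$W_L$.
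\end{proof}

\subsection{Skew field coefficients}
A group is PTFA if it has a finite normal series with torsion-free abelian quotients.
Examples are the groups~$G/G_r^{(k)}$ and the torsion-free nilpotent groups. For such a
group~$\Gamma$, the ring~$\QQ\Gamma$ is an Ore domain~\cite{COT1}. We
write~$\KK_\Gamma$ for its skew field of fractions. If~$\Gamma'\subset\Gamma$ has finite
index, then the dimension of~$\KK_\Gamma$ over~$\KK_{\Gamma'}$ equals this index.

\begin{lem}
\label{rank}
Let~$\Gamma\to\Delta$ be an epimorphism of PTFA groups, and let~$C$ be a chain complex of
finitely generated free $\QQ\Gamma$-modules. Then
\[\dim\HH_i(\KK_\Gamma\otimes C)\le\dim\HH_i(\KK_\Delta\otimes C)\quad\text{for all }i.\]
\end{lem}

\begin{proof}
The kernel~$\Gamma_0$ is PTFA. By a theorem of Strebel~\cite{Str}, a map of free
$\QQ\Gamma_0$-modules is injective if it is injective on $\Gamma_0$-coinvariants. So basis
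elements of~$C$ whose boundaries are independent over~$\KK_\Delta$ have boundaries that are
independent over~$\KK_\Gamma$. Thus the rank of each boundary map over~$\KK_\Gamma$ is at
least its rank over~$\KK_\Delta$.
\end{proof}

\subsection{Signature defects}
Let~$\rho(M_K,\psi)$ be the von Neumann $\rho$-invariant of a
homomorphism~$\psi\colon\pi_1(M_K)\to\Gamma$. If~$\psi$ extends over a four-manifold~$W$
with boundary~$M_K$, then it equals~$\sigma^{(2)}_\Gamma(W)-\sigma(W)$. For a knot~$J$,
let~$\rho_d(J)$ be the average of its Levine--Tristram signatures over the $d$-th roots of
unity, and let~$\rho_\infty(J)$ be the average over the unit circle.

\begin{enumerate}
\item[(R1)] There is a universal constant~$C_0$ such that~$|\rho(M_K,\psi)|$ is at
most~$C_0$ times the crossing number of~$K$, for all~$\psi$. This is Cha's quantitative
form of the Cheeger--Gromov bound~\cite{Cha3}.
\item[(R2)] Let the exterior of a satellite knot~$K$ contain disjoint exteriors of
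companions~$J_1,\dots,J_s$, and let~$K'$ be obtained by replacing these companions with
unknots. Assume that~$\psi$ has abelian image on each of these exteriors. Then~$\psi$
induces a homomorphism~$\psi'$ on~$\pi_1(M_{K'})$, and
\[\rho(M_K,\psi)=\rho(M_{K'},\psi')+\sum_{i}\rho_{d_i}(J_i),\]
where~$d_i\le\infty$ is the order of the image of the meridian of~$J_i$,
see~\cite{COT2,CHL1,CO}.
\end{enumerate}

\begin{lem}
\label{rhobound}
Let~$W$ be as in Lemma~\ref{manifold}, and let~$\psi\colon\pi_1(W)\to\Gamma$ be onto.
Then~$|\rho(M_K,\psi)|\le2g$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\Gamma$ is PTFA and~$\Gamma^{(n+1)}$ is trivial,
\item[(ii)] $c=0$ and~$\Gamma=B\rtimes\ZZ$ for a finite abelian $p$-group~$B$.
\end{enumerate}
\end{lem}

\begin{proof}
For~(i), we apply Lemma~\ref{rank} with~$\Delta$ trivial. It
gives~$\dim\HH_2(W;\KK_\Gamma)\le2g+2c$. Now add to the chain complex of~$W$ free
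generators of degree three whose boundaries represent the~$\ell_i$. Since~$b_3(W)=0$ and
the~$\ell_i$ are independent in~$\HH_2(W;\QQ)$, the new complex has no third homology
over~$\QQ$. Hence it has none over~$\KK_\Gamma$, and the~$\ell_i$ span an isotropic
subspace of dimension~$c$ in~$\HH_2(W;\KK_\Gamma)$. The von Neumann signature is a
homomorphism on the Witt group of~$\KK_\Gamma$ that is bounded by the rank~\cite{COT1}.
So~$|\sigma_\Gamma^{(2)}(W)|\le2g$.

In case~(ii), the group~$\Gamma$ is amenable and lies in Strebel's
class~$D(\mathbf{F}_p)$, see~\cite{CO}. For such groups, the $L^2$-Betti numbers of the
$\Gamma$-cover are at most the Betti numbers of~$W$ over~$\mathbf{F}_p$, see~\cite{Cha2}.
The homology of~$W$ is torsion-free, so the second one is~$2g$.
\end{proof}

\section{Proof of Theorems~\ref{main_thm} and~\ref{stable_thm}}
\label{proof}

Consider the matrices
\[A=\begin{pmatrix}0&1\\-1&1\end{pmatrix},\qquad
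V_0=\begin{pmatrix}0&A\\A^\top-I&0\end{pmatrix}.\]
Start with the standard disc with four untwisted bands~$a_1,a_2,b_1,b_2$, and hook the
$a$-bands around the $b$-bands until the Seifert matrix is~$V_0$. Then the cores of the
$a$-bands still form a zero-framed unlink, and so do the cores of the $b$-bands.
Let~$R(J_1,J_2)$ be the boundary of the surface obtained by tying a knot~$J_1$ into~$a_1$
and a knot~$J_2$ into~$b_1$, without changing the framings. This is a satellite of winding
number zero, along the meridians~$\eta_1$ of~$a_1$ and~$\eta_2$ of~$b_1$. It has the
following properties.

\begin{enumerate}
\item If~$J_1$ or~$J_2$ is trivial, then~$R(J_1,J_2)$ is ribbon, since one of the two
unlinks is unchanged.
\item We have~$\gt(R(J_1,J_2))\le1$. Indeed,~$V_0$ restricts
to~$\left(\begin{smallmatrix}0&0\\-1&0\end{smallmatrix}\right)$ on the span of~$a_1$
and~$b_1$, so this subgroup is Alexander-trivial.
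\item The rational Alexander module is free over~$\QQ[t^{\pm1}]/(t-1+t^{-1})$ with
basis~$\eta_1,\eta_2$. Indeed,~$A^2=A-I$, so the two nonzero blocks of~$tV_0-V_0^\top$
are~$A(tI-A)$ and~$A^\top(tA^\top-I)$. Each presents one copy of this field, in which the
two corresponding band meridians are nonzero.
\end{enumerate}

Fix integers~$n\ge1$ and~$q\ge3$, and two knots~$J_1,J_2$. Define
\[R_1=R(qJ_1,qJ_2),\qquad R_{k+1}=R(qR_k,qR_k).\]
The exterior of a connected sum contains disjoint copies of the exteriors of its summands,
all with the same meridian up to homotopy. So~$M=M_{mR_n}$ contains~$m$ disjoint copies of
the exterior of~$R_n$. We call them the \emph{pieces of depth~$0$}. For~$k<n$, a piece of
depth~$k$ is a copy of the exterior of~$R_{n-k}$. It contains~$2q$ disjoint exteriors of
summands of its two companions, which are the \emph{pieces of depth~$k+1$}. Among these,
$q$~have meridians homotopic to~$\eta_1$, and~$q$ have meridians homotopic to~$\eta_2$.

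The~$m(2q)^n$ pieces of depth~$n$ are exteriors of~$J_1$ and~$J_2$. As~$\eta_1$
and~$\eta_2$ are null-homologous, the fundamental group of a piece of depth~$k$ maps
into~$\pi_1(M)^{(k)}$. Both theorems rest on the following statement.

\begin{prop}
\label{survive}
Let~$L$ be $(n.5)$-solvable, and assume that~$g=\gt(mR_n\#L)$
satisfies~$g\le(1-3/q)m$. Let~$W$ be the manifold with boundary~$M$ given by
Lemma~\ref{manifold}, and let~$G=\pi_1(W)$. Then at least~$m$ pieces of depth~$n$ have a
meridian that is nontrivial in~$G/G_r^{(n+1)}$.
\end{prop}

We first deduce the theorems. In the situation of Proposition~\ref{survive}, let~$\psi$ be
the projection onto~$\Gamma=G/G_r^{(n+1)}$. This group is torsion-free, and the pieces of
depth~$n$ map to its abelian subgroup~$\Gamma^{(n)}$. Let~$s_i$ be the number of these
pieces that come from~$J_i$ and have a nontrivial meridian in~$\Gamma$. If we replace~$J_1$
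and~$J_2$ with unknots, then~$mR_n$ becomes the $m$-fold sum of a knot that depends only
on~$n$ and~$q$. So~(R1),~(R2) and Lemma~\ref{rhobound} give
\begin{equation}
\label{estimate}
|s_1\rho_\infty(J_1)+s_2\rho_\infty(J_2)|\le Cm,\qquad m\le s_1+s_2\le m(2q)^n,
\tag{$*$}
\end{equation}
for a constant~$C$ that depends only on~$n$ and~$q$. Recall that~$\rho_\infty$ is additive
and equals~$\pm\frac43$ on the trefoils.

For Theorem~\ref{stable_thm}, choose~$q\ge\max(3,3/\varepsilon)$. Let~$J_1=J_2$ be a sum of
an even number of right-handed trefoils with~$|\rho_\infty(J_1)|>C$, and let~$K=R_n$. This
knot is $(n)$-solvable by~(S1),~(S2) and~(1). Since~\eqref{estimate} cannot hold, we
have~$\gt(mK\#L)>(1-3/q)m$ for all~$m$ and~$L$. Together with~(2), this also
gives~$\gt(K)=1$.

For Theorem~\ref{main_thm}, let~$m$ be the genus to be realised and choose~$q=3m$.
Let~$J_1$ be a sum of an even number of right-handed trefoils, and~$J_2$ a sum of an even
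number of left-handed trefoils, such that
\[|\rho_\infty(J_2)|>Cm,\qquad
|\rho_\infty(J_1)|>\bigl(m(2q)^n+1\bigr)|\rho_\infty(J_2)|.\]
Applying~(S2) to each variable separately, we see that~$R_1$ is $(1)$-solvable,
$1$-positive and $1$-negative. Hence~$mR_n$ is $(n)$-solvable and $n$-bipolar.
Again~\eqref{estimate} cannot hold, whether or not~$s_1$ is zero. So~$\gt(mR_n)>m-1$,
and~(2) gives~$\gt(mR_n)=m$.
\smallskip

We turn to Proposition~\ref{survive}, and keep its assumptions for the rest of this
section. A \emph{stage of depth~$k$} consists of a connected cover~$Z\to W$ of finite
degree~$d$, an epimorphism~$\phi\colon\pi_1(Z)\to N$ onto a torsion-free nilpotent group,
and a nontrivial central element~$z\in N$, subject to four conditions.

\begin{enumerate}
\item[(a)] The group~$N/\langle z\rangle$ is torsion-free.
\item[(b)] The subgroup~$\ker\phi$ of~$G$ contains~$G_r^{(k+1)}$.
\item[(c)] We have~$\HH_*(\partial Z;\KK_N)=0$ and~$\dim\HH_2(Z;\KK_N)\le(2g+2c)d$.
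\item[(d)] There are at least~$md$ good lifts of pieces of depth~$k$.
\end{enumerate}

\noindent
Here a \emph{good lift} of a piece is a component of its preimage in~$Z$ that projects
homeomorphically, and whose meridian is sent to~$z$ by~$\phi$. As~$z$ is central, this does
not depend on a path to the base point. A knot group is generated by conjugates of a
meridian, so on a good lift,~$\phi$ is the abelianisation map onto~$\langle z\rangle$.

Given a stage, let~$\widetilde Z$ be the cover corresponding to~$\ker\phi$, and
let~$f=z-1+z^{-1}\in\QQ N$. The curves~$\eta_1$ and~$\eta_2$ in a good lift of depth~$k<n$
lift to closed curves in~$\widetilde Z$. By~(3), their classes
in~$\HH_1(\widetilde Z;\QQ)$ are annihilated by~$f$.

\begin{lem}
\label{half}
Consider a stage of depth~$k<n$. Among the curves~$\eta_1$ and~$\eta_2$ in the good lifts,
there are~$s\ge(m-g)d$ whose lifts~$x_1,\dots,x_s$ to~$\widetilde Z$ form a basis of a free
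$\QQ N/(f)$-submodule of~$\HH_1(\widetilde Z;\QQ)$.
\end{lem}

\begin{proof}
\emph{The valuation ring.} The element~$f$ is central and fixed by the involution. The
ring~$\QQ N$ is free over~$\QQ[z^{\pm1}]$, so every nonzero element is divisible by a
largest power~$f^\nu$. The quotient~$\QQ N/(f)$ is a twisted group algebra
of~$N/\langle z\rangle$ over the field~$\QQ[z^{\pm1}]/(f)$. By~(a), this group is
torsion-free nilpotent and hence orderable, so~$\QQ N/(f)$ is a domain. Thus~$\nu$ is a
valuation, and it extends to~$\KK=\KK_N$.

Let~$\OO\subset\KK$ be the valuation ring. Its nonzero one-sided ideals are the
ideals~$f^j\OO$. In particular,~$\OO$ is a principal ideal domain and~$\KK/\OO$ is an
injective $\OO$-module. The residue skew field~$\kappa=\OO/f\OO$ contains~$\QQ N/(f)$.
From now on, homology has coefficients in~$\OO$ unless indicated otherwise.
\smallskip

\noindent
\emph{The linking form.} Let~$Y=\partial Z$. By~(c), the Bockstein map, Poincar\'e duality
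and evaluation give isomorphisms
\[\HH_1(Y)\cong\HH_2(Y;\KK/\OO)\cong\HH^1(Y;\KK/\OO)\cong
\overline{\Hom}_\OO(\HH_1(Y),\KK/\OO).\]
They define a linking form~$\lk$ on~$\HH_1(Y)$.

Let~$X\subset Y$ be a union of~$md$ good lifts and let~$T=\HH_1(X)$. The ring~$\OO$ is
torsion-free, hence flat, over~$\QQ[z^{\pm1}]$. So by~(3), the module~$T$ is a
$\kappa$-vector space of dimension~$2md$, with a basis consisting of one lift of each
curve~$\eta_1,\eta_2$ in~$X$. Flatness also shows that~$\HH_*(X;\KK)=0$ and
that~$T\to\HH_1(X,\partial X)$ is an isomorphism, because the corresponding statements hold
for the infinite cyclic cover of a knot exterior. Therefore
\[T\cong\HH_2(X;\KK/\OO)\cong\HH^1(X,\partial X;\KK/\OO)\cong
\overline{\Hom}_\OO(T,\KK/\OO).\]
By naturality, this is the adjoint of the pull-back of~$\lk$ to~$T$. Hence~$T$ injects
into~$\HH_1(Y)$, and~$\lk$ is nonsingular on~$T$.
\smallskip

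\noindent
\emph{The error term.} Let~$P=\partial\HH_2(Z,Y)$ be the kernel of~$\HH_1(Y)\to\HH_1(Z)$,
and let~$P_0\subset P$ be the image of the torsion submodule of~$\HH_2(Z,Y)$. A torsion
class comes from~$\HH_3(Z,Y;\KK/\OO)\cong\HH^1(Z;\KK/\OO)$, so linking with its boundary
factors through~$\HH_1(Z)$. This gives~$\lk(P_0,P)=0$.

The module~$P/P_0$ is the cokernel of the map~$\HH_2(Z)\to\HH_2(Z,Y)/\mathrm{torsion}$. By
duality, it is presented by a matrix of the intersection form
on~$\HH_2(Z)/\mathrm{torsion}$. By~(c), this matrix has size at most~$(2g+2c)d$.

Since~$k<n$, condition~(b) gives~$G^{(n)}\subset\ker\phi$. So the translates of
the~$\ell_i$ and~$\ell_i^*$ by a set of coset representatives for~$\pi_1(Z)$ in~$G$
define~$2cd$ classes in~$\HH_2(Z)$. Their intersection matrix has the
form~$\left(\begin{smallmatrix}0&I\\I&*\end{smallmatrix}\right)$. It is invertible, so
these classes span an orthogonal summand that does not contribute to the cokernel.
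Hence~$P/P_0$ is generated by~$2gd$ elements. As~$\OO$ is a principal ideal domain, so is
each of its submodules.
\smallskip

\noindent
\emph{The count.} Let~$Q=T\cap P$ and~$Q_0=T\cap P_0$. The space~$Q/Q_0$ embeds in~$P/P_0$,
and~$Q_0$ is orthogonal to~$Q$ for a nonsingular form on~$T$. Thus
\[\dim_\kappa Q-\dim_\kappa Q_0\le2gd,\qquad\dim_\kappa Q+\dim_\kappa Q_0\le2md.\]
So the image~$T/Q$ of~$T$ in~$\HH_1(Z)$ has dimension~$s\ge(m-g)d$. Choose basis
curves~$x_1,\dots,x_s$ of~$T$ whose images are independent over~$\kappa$. A
relation~$\sum r_ix_i=0$ in~$\HH_1(\widetilde Z;\QQ)$, with~$r_i\in\QQ N$, also holds
in~$\HH_1(Z;\OO)$. Hence every~$r_i$ vanishes in~$\kappa$, that is,~$r_i\in(f)$.
\end{proof}

We need three standard facts about a finitely generated nilpotent group~$N$,
see~\cite[Chapters~10 and~11]{Pas}. It has a torsion-free normal subgroup of finite index.
The ring~$\QQ N$ is Noetherian. Finally, the augmentation ideal~$I$ of~$\QQ N$ is
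polycentral, and therefore has the Artin--Rees property: if~$E_0$ is a submodule of a
finitely generated module~$E$, then~$I^jE\cap E_0\subset IE_0$ for some~$j$.

\begin{proof}[Proof of Proposition~\ref{survive}]
It suffices to construct a stage of depth~$n$. Indeed, a piece has at most~$d$ good lifts,
so by~(d) at least~$m$ pieces of depth~$n$ have one. By~(b), their meridians do not lie
in~$G_r^{(n+1)}$.

A stage of depth~$0$ is given by~$Z=W$ and the abelianisation
map~$G\to\langle z\rangle\cong\ZZ$. Condition~(c) follows from Lemma~\ref{rank} and the
fact that the Alexander module is torsion. Now assume that we have a stage of depth~$k<n$,
and let~$x_1,\dots,x_s$ be given by Lemma~\ref{half}. Our assumption on~$g$
gives~$s\ge3md/q$.
\smallskip

\noindent
\emph{An invariant functional.} Let~$N_1\subset N$ be the preimage of a torsion-free normal
subgroup of finite index~$u$ in~$N/\langle z^6\rangle$. Then~$z$ has order exactly six
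in~$N/N_1$. Let~$Z_1\to Z$ be the corresponding cover of degree~$u$.

Choose coset representatives~$\gamma$ for~$N_1\langle z\rangle$ in~$N$, and let~$S$ be the
set of all elements~$\gamma$ and~$\gamma z$. These~$u/3$ elements lie in distinct cosets
of~$N_1$. As~$f$ divides~$z^6-1$, they form a $\QQ$-basis of~$\QQ[N/N_1]/(f)$.

Let~$E=\HH_1(\widetilde Z;\QQ)$, and let~$E_0$ be the $\QQ N$-submodule generated by
the~$x_i$. By Lemma~\ref{half}, the classes~$\gamma x_i$ with~$\gamma\in S$ form a basis of
the $N_1$-coinvariants of~$E_0$. So there is an $N_1$-invariant linear
map~$\theta\colon E_0\to\QQ$ with
\[\theta(\gamma x_i)=1\quad\text{for all }\gamma\in S\text{ and }1\le i\le s.\]

\noindent
\emph{The next nilpotent group.} The $\QQ N_1$-module~$E'=E/\ker\theta$ is finitely
generated, and it contains the trivial module~$E_0/\ker\theta=\QQ$. Let~$I$ be the
augmentation ideal of~$\QQ N_1$. By the Artin--Rees property, this copy of~$\QQ$ injects
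into~$U=E'/I^jE'$ for some~$j$.

Let~$H$ be the kernel of the composition~$\ker\phi\to E\to U$. It is normal
in~$\pi_1(Z_1)$, and we set~$N_2=\pi_1(Z_1)/H$. This finitely generated group maps
onto~$N_1$. The kernel is a subgroup of~$U$, so it is torsion-free abelian and~$N_1$ acts
nilpotently on it. Hence~$N_2$ is torsion-free and nilpotent.

The curves~$\gamma x_i$ with~$\gamma\in S$ project to~$su/3$ distinct closed curves
in~$Z_1$. They all represent the same element~$z'\in N_2$, namely~$1\in\QQ\subset U$. This
element is nontrivial, and it is central because~$N_1$ fixes it.

Finally, let~$N'\subset N_2$ be the preimage of a torsion-free normal subgroup of finite
index~$v$ in~$N_2/\langle z'\rangle$. Let~$Z'\to Z_1$ be the corresponding cover, with its
epimorphism~$\phi'\colon\pi_1(Z')\to N'$. The degree of~$Z'$ over~$W$ is~$d'=duv$.
\smallskip

\noindent
\emph{Verification of the four conditions.} We claim that~$Z'$,~$\phi'$ and~$z'$ form a
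stage of depth~$k+1$. Condition~(a) holds by construction. We have~$\ker\phi'=H$,
and~$\ker\phi/H$ is torsion-free abelian. So~$H$ contains~$G_r^{(k+2)}$, which is~(b).

For~(c), consider the dimensions of the homology groups of the cover and of its boundary,
with skew field coefficients. They are multiplied by~$u$ when we pass from~$(Z,N)$
to~$(Z_1,N_1)$. By Lemma~\ref{rank}, they do not increase when we pass to~$(Z_1,N_2)$. They
are multiplied by~$v$ when we pass to~$(Z',N')$. This proves~(c).

For~(d), recall that each curve~$\eta_1$ or~$\eta_2$ in a good lift in~$Z$ is homotopic,
within this lift, to the meridians of~$q$ lifted pieces of depth~$k+1$. The map~$\phi$ is
trivial on these pieces and on the homotopies, so they all lift to~$Z_1$. Hence
our~$su/3$ curves in~$Z_1$ give~$qsu/3$ distinct homeomorphic lifts of pieces of
depth~$k+1$, each with meridian sent to~$z'$. The fundamental group of such a lift maps
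onto~$\langle z'\rangle\subset N'$, so its preimage in~$Z'$ consists of~$v$ good lifts.
Altogether, we have found
\[qsuv/3\ge mduv=md'\]
good lifts. This proves~(d) and completes the induction.
\end{proof}

\section{Proof of Theorem~\ref{seifert_thm}}
\label{proof2}

Let~$\Lambda=\ZZ[t^{\pm1}]$. Feller and Lewark proved that a knot has algebraic genus at
most~$g$ if and only if its Blanchfield pairing is presented by a Hermitian matrix~$A(t)$
of size~$2g$ over~$\Lambda$ such that~$A(1)$ has signature
zero~\cite[Theorem~1.1 and its corollaries]{FL2}. As in the work of Borodzik and
Friedl~\cite{BoFr}, they obtain such a matrix from a four-manifold with fundamental
group~$\ZZ$. We need a version that makes no assumption on the fundamental group.

\begin{prop}
\label{presentation}
Let~$K$ be a knot with Seifert matrix~$V$ and~$\gt(K)=g$, and let~$W$ be given by
Lemma~\ref{manifold} with~$L$ the unknot and~$c=0$. If the
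map~$\HH_1(M_K;\Lambda)\to\HH_1(W;\Lambda)$ is zero, then~$\ga(V)\le g$.
\end{prop}

Again, we first deduce the theorem. Every knot with Seifert matrix~$V$
satisfies~$t(V)\le\gt\le\ga(V)$. For the first inequality see~\cite{Tay} and, in the
locally flat setting,~\cite{LM}. For the second one see~\cite{FL1}.

Let~$2h$ be the size of~$V$. Choose a direct summand of rank~$h-t(V)$ on which~$V$
vanishes, and extend a basis of it to a symplectic basis. As in Section~\ref{proof}, we can
realise~$V$ by a disc with~$2h$ bands such that the cores of the first~$h-t(V)$ bands form
a zero-framed unlink. Surgery along this unlink in the four-ball shows that the
boundary~$K_0$ has~$\gt(K_0)=t(V)$.

The signatures of a trefoil all have the same sign. They have absolute value two at
arguments strictly between~$\pi/3$ and~$5\pi/3$, and for~$d\ge2$ this arc contains at least
half of the $d$-th roots of unity. So the sum~$J$ of~$e$ right-handed trefoils
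satisfies~$|\rho_d(J)|\ge e$ for~$2\le d\le\infty$, always with the same sign. Using~(R1),
we choose~$e$ larger than~$2h+\sup_{\psi'}|\rho(M_{K_0},\psi')|$.

Let~$K_i$ be obtained from~$K_0$ by tying~$J$ into each of the first~$i$ bands. All these
knots have Seifert matrix~$V$. Cutting the $i$-th band turns~$K_{i-1}$ and~$K_i$ into the
same link, so their four-genera differ by at most one. It therefore suffices to show
that~$K=K_{2h}$ has~$\gt(K)\ge\ga(V)$.

Let~$W$ be as in Proposition~\ref{presentation}, and let~$E=\HH_1(W;\Lambda)$. The
meridians of the bands generate~$\HH_1(M_K;\Lambda)$. Suppose that one of them has a
nonzero image~$x\in E$. Choose a maximal ideal~$\mathfrak m\subset\Lambda$ that contains
the annihilator of~$x$. By Krull's intersection theorem,~$x$ is nonzero
in~$B=E/\mathfrak m^jE$ for some~$j$. The field~$\Lambda/\mathfrak m$ is finite, so~$B$ is
a finite abelian $p$-group. Consider the epimorphism
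\[\psi\colon\pi_1(W)\to E\rtimes\ZZ\to B\rtimes\ZZ.\]
It maps each of the~$2h$ exteriors of~$J$ into~$B$, and at least one of them nontrivially.
By~(R2) and the choice of~$e$, we get~$|\rho(M_K,\psi)|>2h\ge2\gt(K)$. This contradicts
Lemma~\ref{rhobound}. So the map~$\HH_1(M_K;\Lambda)\to E$ is zero, and
Proposition~\ref{presentation} gives~$\gt(K)\ge\ga(V)$.

\begin{proof}[Proof of Proposition~\ref{presentation}]
Write~$M=M_K$. Since~$\HH_*(M;\QQ(t))=0$, we can identify~$\HH_2(W;\QQ(t))$
with~$\HH_2(W,M;\QQ(t))$, and the intersection form~$\lambda$ on this space is nonsingular.
Let~$F_0$ be the image of~$\HH_2(W;\Lambda)$ in it. Let~$F$ be the double dual of~$F_0$,
that is, the intersection of its localisations at the primes of height one. The
module~$F$ is projective because~$\Lambda$ has global dimension two, and finitely generated
projective $\Lambda$-modules are free. The form~$\lambda$ takes values in~$\Lambda$
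on~$F$. Let~$A(t)$ be its matrix in a basis of~$F$.

Localise at the prime~$(t-1)$, whose residue field is~$\QQ$. The element~$t-1$ acts
invertibly on~$\HH_1(W;\Lambda)$, so this module localises to zero.
Also~$\HH_3(W;\QQ)=0$. By the universal coefficient theorem, the localisation
of~$\HH_2(W;\Lambda)$ is free and reduces to~$\HH_2(W;\QQ)$. Hence~$A(1)$ is a matrix of
the rational intersection form of~$W$. It has size~$2g$ and signature zero.

Let~$F^\#\supset F$ be the dual lattice with respect to~$\lambda$. Then~$A(t)$ presents the
$\QQ(t)/\Lambda$-valued pairing induced by~$\lambda$ on~$F^\#/F$. The image
of~$\HH_2(W,M;\Lambda)$ lies in~$F^\#$. By duality and the universal coefficient theorem,
it equals~$F^\#$ after localising at any prime of height one.

By assumption, the boundary map~$\partial\colon\HH_2(W,M;\Lambda)\to\HH_1(M;\Lambda)$ is
onto. Its kernel maps into~$F$. So~$\partial x\mapsto[x]$ defines a homomorphism
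\[\iota\colon\HH_1(M;\Lambda)\to F^\#/F,\]
which is onto at every prime of height one. Up to a global sign, the Blanchfield pairing
of~$\partial x$ and~$\partial y$ equals~$\lambda(x,y)$ modulo~$\Lambda$. To see this, let a
multiple~$\delta\,\partial x$ with~$\delta\neq0$ bound a chain~$w$ in~$M$, and intersect
the cycle~$\delta x-w$ with~$y$. Thus~$\iota$ preserves the pairings up to this sign.

The Blanchfield pairing is nonsingular, so~$\iota$ is injective and its image is an
orthogonal direct summand. The complementary summand vanishes at every prime of height
one. But~$F^\#/F$ has no nonzero submodule with this property, because~$F$ is the
intersection of its localisations. Hence~$\iota$ is an isomorphism, and~$\pm A(t)$ presents
the Blanchfield pairing of~$K$. The theorem of Feller and Lewark now gives~$\ga(V)\le g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFLL} S.~Baader, P.~Feller, L.~Lewark, L.~Liechti, \emph{On the topological
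4-genus of torus knots}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{BF} M.~Borodzik, P.~Feller, \emph{Up to topological concordance links are strongly
quasipositive}, J. Math. Pures Appl. 132 (2019).

\bibitem{BoFr} M.~Borodzik, S.~Friedl, \emph{The unknotting number and classical
invariants, I}, Algebr. Geom. Topol. 15 (2015).

\bibitem{Cha1} J.~C.~Cha, \emph{Topological minimal genus and $L^2$-signatures}, Algebr.
Geom. Topol. 8 (2008).

\bibitem{Cha2} J.~C.~Cha, \emph{Amenable $L^2$-theoretic methods and knot concordance},
Int. Math. Res. Not. (2014).

\bibitem{Cha3} J.~C.~Cha, \emph{A topological approach to Cheeger--Gromov universal bounds
for von Neumann $\rho$-invariants}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{CMP} J.~C.~Cha, A.~N.~Miller, M.~Powell, \emph{Two-solvable and two-bipolar knots
with large four-genera}, Math. Res. Lett. 28 (2021).

\bibitem{CO} J.~C.~Cha, K.~Orr, \emph{$L^2$-signatures, homology localization, and amenable
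groups}, Comm. Pure Appl. Math. 65 (2012).

\bibitem{CHH} T.~Cochran, S.~Harvey, P.~Horn, \emph{Filtering smooth concordance classes of
topologically slice knots}, Geom. Topol. 17 (2013).

\bibitem{CHL1} T.~Cochran, S.~Harvey, C.~Leidy, \emph{Knot concordance and higher-order
Blanchfield duality}, Geom. Topol. 13 (2009).

\bibitem{CHL2} T.~Cochran, S.~Harvey, C.~Leidy, \emph{Primary decomposition and the fractal
nature of knot concordance}, Math. Ann. 351 (2011).

\bibitem{COT1} T.~Cochran, K.~Orr, P.~Teichner, \emph{Knot concordance, Whitney towers and
$L^2$-signatures}, Ann. of Math. 157 (2003).

\bibitem{COT2} T.~Cochran, K.~Orr, P.~Teichner, \emph{Structure in the classical knot
concordance group}, Comment. Math. Helv. 79 (2004).

\bibitem{CT} T.~Cochran, P.~Teichner, \emph{Knot concordance and von Neumann
$\rho$-invariants}, Duke Math. J. 137 (2007).

\bibitem{FL1} P.~Feller, L.~Lewark, \emph{On classical upper bounds for slice genera},
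Selecta Math. 24 (2018).

\bibitem{FL2} P.~Feller, L.~Lewark, \emph{Balanced algebraic unknotting, linking forms, and
surfaces in three- and four-space}, J. Differential Geom. 127 (2024).

\bibitem{Free} M.~Freedman, \emph{The topology of four-dimensional manifolds},
J. Differential Geom. 17 (1982).

\bibitem{Gil} P.~Gilmer, \emph{On the slice genus of knots}, Invent. Math. 66 (1982).

\bibitem{Kim} T.~Kim, \emph{An infinite family of non-concordant knots having the same
Seifert form}, Comment. Math. Helv. 80 (2005).

\bibitem{LM} L.~Lewark, D.~McCoy, \emph{On calculating the slice genera of 11- and
12-crossing knots}, Exp. Math. 28 (2019).

\bibitem{Lie} L.~Liechti, \emph{Divide knots of maximal genus defect}, arXiv:2004.04053.

\bibitem{Liv1} C.~Livingston, \emph{Seifert forms and concordance}, Geom. Topol. 6 (2002).

\bibitem{Liv2} C.~Livingston, \emph{The stable 4-genus of knots}, Algebr. Geom. Topol. 10
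(2010).

\bibitem{Pas} D.~Passman, \emph{The algebraic structure of group rings}, Wiley, 1977.

\bibitem{Pow} M.~Powell, \emph{The four-genus of a link, Levine--Tristram signatures and
satellites}, J. Knot Theory Ramifications 26 (2017).

\bibitem{Str} R.~Strebel, \emph{Homological methods applied to the derived series of
groups}, Comment. Math. Helv. 49 (1974).

\bibitem{Tay} L.~Taylor, \emph{On the genera of knots}, in: Topology of low-dimensional
manifolds, Lecture Notes in Math. 722, Springer, 1979.

\end{thebibliography}

\end{document}
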